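\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Uid}{U_{\mathrm{id}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\title{WKB asymptotics of Stokes matrices\\ away from the caterpillar line}
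\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Stokes matrices of a rank $n$ linear system with a small parameter $\eps$, a simple pole with Hermitian residue $A$, and a double pole with real diagonal leading term $u$. Alekseev, Neitzke, Xu and Zhou conjectured that, for generic $(u,A)$, the generalized minors of these matrices have WKB expansions whose real leading exponents are periods of the spectral curve and obey the rhombus inequalities. They proved this in a degenerate limit of $u$, the caterpillar line.

We prove the conjecture for every $n$, every regular $u$, and all $A$ in an open set of full measure. We also identify the entire expansion, phase included, with the Voros symbol of an open path on the spectral curve. The proof uses no Borel summation and no spectral networks. It rests on the fact that Voros symbols are adiabatic invariants of the isomonodromy flow to all orders. Finally, we show that genericity cannot be dropped: for $n=3$ the leading exponent fails to exist on a real hypersurface along which the spectral curve is smooth.
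\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Stokes matrices and spectral curves}

Let $n\ge2$. We consider the system
\begin{equation}\label{ode}
\eps\frac{dF}{dz}=\varphi(z)F,\qquad \varphi(z)=\I u-\frac{1}{2\pi\I}\frac Az ,
\end{equation}
where $\eps>0$, $A\in\Herm(n)$, and $u$ is a real diagonal matrix with distinct entries. After a permutation of coordinates, $u$ lies in $\Uid=\{u_1<\dots<u_n\}$, and we assume this throughout. The monodromy data are an upper triangular Stokes matrix $S_+=S_+(u,A,\eps)$ and its adjoint $S_-$. We put $S=S_-S_+$.

For any matrix $Y$, let $Y^{(k)}$ be its upper left $k\times k$ corner. If $Y$ is Hermitian, let $\lambda^{(k)}_1(Y)\le\dots\le\lambda^{(k)}_k(Y)$ be the eigenvalues of $Y^{(k)}$. The array $\lambda(Y)=(\lambda^{(k)}_j(Y))$ is the \emph{Gelfand--Tsetlin pattern} of $Y$. For $1\le i\le k\le n$, the \emph{generalized minor} $\Delta^{(k)}_i$ is the minor of $S_+$ with rows $1,\dots,i$ and columns $k-i+1,\dots,k$.

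It is convenient to write $\varphi=\frac{\I}{2\pi z}M(z)$ with $M(z)=2\pi zu+A$. The \emph{spectral curve} and its canonical form are then
\[
\Gamma(u,A)=\{P_{u,A}(z,w)=0,\ z\ne0\},\qquad P_{u,A}=\det(w-M(z)),\qquad \omega=\frac{\I}{2\pi}\,w\,\frac{dz}{z}.
\]
The period of a cycle $\gamma$ is $Z(\gamma)=\int_\gamma\omega$. We call $(u,A)$ \emph{regular} if $A$ has simple spectrum and $\Gamma(u,A)$ is smooth. The involution $\iota(z,w)=(\bar z,\bar w)$ preserves the curve, and $\iota^*\omega=-\bar\omega$.

\subsection{The conjecture and earlier work}

\begin{conj}[{\cite[Conjecture 1.2]{ANXZ}}]\label{conj}
For generic $(u,A)$ there are asymptotic expansions
\[
\log\Delta^{(k)}_i\sim\eps^{-1}\delta^{(k)}_i+(\delta^{(k)}_i)_0+\eps(\delta^{(k)}_i)_1+\cdots\qquad(\eps\to0),
\]
and cycles $L^{(k)}_i$ on $\Gamma(u,A)$ such that $l^{(k)}_i:=\re\delta^{(k)}_i$ equals $-\frac12Z(L^{(k)}_i)$. The numbers $l^{(k)}_i$ satisfy the rhombus inequalities.
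\end{conj}

If we write $l^{(k)}_i=\frac12\sum_{j=k-i+1}^k\xi^{(k)}_j$, the rhombus inequalities take the interlacing form
\begin{equation}\label{interlace}
\xi^{(k+1)}_j\le\xi^{(k)}_j\le\xi^{(k+1)}_{j+1}.
\end{equation}

Alekseev, Neitzke, Xu and Zhou \cite{ANXZ} proved the conjecture for the regularized Stokes matrices on the \emph{caterpillar line}, that is, in the limit $(u_{j+1}-u_j)/(u_j-u_{j-1})\to\infty$, where Xu \cite{Xu} had found closed formulas. This covers $n=2$. For $n=3$, $u$ near the caterpillar line and $A$ nearly diagonal, they deduced it from the exact WKB conjecture of \cite{GMN}. For $n>3$ that deduction needs a further conjecture about spectral networks. They also showed, using \cite{Boalch,AD}, that the inequalities follow once the expansions are assumed to exist. The recent work of Liu \cite{Liu} likewise concerns the caterpillar limit and assumes the exact WKB conjecture. For $n\ge3$ we know of no earlier unconditional result on Conjecture~\ref{conj} for generic $A$ at any point of $\Uid$.

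\subsection{Main results}

The curve has $n$ branches $w=2\pi u_jz+t_j+O(1/z)$ at infinity, where $t_j=A_{jj}$. Let $\infty_j^\pm$ denote the ray $z\to\pm\infty$ on the $j$-th branch. A path $\gamma$ joining two such rays has a \emph{Voros symbol}
\[
X_\gamma=\exp\big(\eps^{-1}Z(\gamma)+x_0+\eps x_1+\cdots\big).
\]
This is a formal series, defined up to sign, which is computed from formal WKB solutions along $\gamma$ (Section~\ref{ssec:voros}). Here $Z(\gamma)$ is a regularized period. Let $X^{[N]}_\gamma$ be the function obtained by stopping the exponent at $\eps^Nx_N$. We write $f\sim X_\gamma$ if $f=X_\gamma^{[N]}(1+O(\eps^N))$ for all $N$.

\begin{thm}\label{main}
There is an open set $\cG\subset\Uid\times\Herm(n)$ of regular pairs with the following properties.
\begin{enumerate}
\item For every $u\in\Uid$, the set $\cG_u=\{A:(u,A)\in\cG\}$ has full Lebesgue measure.
\item Near each point of $\cG$ there are continuously varying paths $\gamma^{(k)}_j$ on $\Gamma(u,A)$, from $\infty^+_j$ to $\infty^-_{k+1-j}$ $(1\le j\le k\le n)$, such that, locally uniformly in $(u,A)$,
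\begin{equation}\label{mainasy}
\Delta^{(k)}_i\sim\pm\prod_{j=k-i+1}^kX_{\gamma^{(k)}_j},\qquad
\lambda^{(k)}_j(S)\sim\big|X_{\gamma^{(k)}_j}\big|^2 .
\end{equation}
\item The closed cycles $V^{(k)}_j=\iota\gamma^{(k)}_j-\gamma^{(k)}_j$ have real periods, and the numbers
$\xi^{(k)}_j=-Z(V^{(k)}_j)=2\re Z(\gamma^{(k)}_j)$ satisfy \eqref{interlace} strictly.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds for all $n$, with $L^{(k)}_i=\sum_{j=k-i+1}^kV^{(k)}_j$.
\end{thm}

The paths are explicit near the caterpillar line, where the $V^{(k)}_j$ are the vanishing cycles of \cite{ANXZ}. For other $u$ they are obtained by parallel transport along a deformation of the curve that keeps the real parts of all closed periods fixed.

The theorem has consequences for the range of the exponents and for other coordinates on the space of Stokes matrices.

\begin{cor}\label{cor}
Fix $u\in\Uid$.
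\begin{enumerate}
\item On every ball $\{\|A\|<a\}$, the maps $A\mapsto\xi(u,A)$ and $A\mapsto\lambda(A)$ push Lebesgue measure forward to the same measure. In particular, the values of $\xi(u,\cdot)$ are dense in the cone \eqref{interlace}.
\item Let $f$ be a nonzero rational function of the entries of an upper triangular matrix, for example a matrix entry on or above the diagonal. On an open set of $A$ of full measure, $f(S_+)\sim c\,X_\gamma$, where $c\in\C^\times$ and the integer combination of paths $\gamma$ are locally constant.
\end{enumerate}
\end{cor}

Near the caterpillar line we also get an estimate that is uniform in $u$ (Proposition~\ref{near}). It gives, at leading order and with bounded remainder, the uniformity asked for in \cite[Conjecture 2.6]{ANXZ}.

One might hope that the leading exponents exist whenever the spectral curve is smooth. This is false, and the exceptional set can have real codimension one.

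\begin{thm}\label{sharp}
Let $n=3$. There are $u\in\Uid$ and a nonempty relatively open subset of the real hypersurface $\{A_{22}=\lambda^{(3)}_2(A)\}$ on which $(u,A)$ is regular, but neither $\eps\log|\Delta^{(2)}_1|$ nor $\eps\log\lambda^{(2)}_2(S)$ has a limit as $\eps\to0$.
\end{thm}

\subsection{The method}

The proof of Theorem~\ref{main} has three steps.
\begin{itemize}
\item For $u$ close to the caterpillar line, each minor can be computed along a contour made of two real half-lines and a semicircle. The flow is unitary on the half-lines and has a dominant direction on the semicircle, so elementary estimates suffice.
\item The isomonodromy flow in $u$ preserves $S_+$ exactly. We show that it preserves Voros symbols to all orders in $\eps$, for every initial condition, as long as the spectral curve stays smooth.
\item The flow also preserves volume. We deduce that, for almost every $A$, the curve stays smooth until $u$ is close to the caterpillar line.
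\end{itemize}

Several of the ideas involved are known. The picture of small-$\eps$ isomonodromy as a fast isospectral motion together with a slow Whitham deformation of the spectral curve is developed by Takasaki \cite{Takasaki}, Krichever \cite{Krichever} and Kapaev \cite{Kapaev}. Xu \cite[\S1.4.3]{Xu} proposed it as an approach to the WKB analysis of \eqref{ode} and its quantum version. Voros symbols go back to \cite{Voros}, and their independence of the isomonodromic time is familiar in rank two; see for instance \cite{Iwaki}. The third step is an instance of the principle that measure preserving flows avoid small sets \cite{Aizenman}.

\subsection{Future directions}

We do not describe the complement of $\cG$ explicitly. It would be natural for it to lie in the union of the non-regular locus and the walls where a nonzero $\iota$-anti-invariant cycle has zero period. We also do not know whether $\xi(u,\cdot)$ extends continuously to $\Herm(n)$. The case of complex $\eps$, and the conjectures of \cite{ANXZ} about the shape of spectral networks and finite webs, are not addressed here.

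\subsection{Outline of the paper}

In Section~\ref{sec:formal} we define Voros symbols and show that they are formal first integrals of the isomonodromy flow. In Section~\ref{sec:whitham} we turn this into an estimate along Whitham deformations. Section~\ref{sec:near} treats a neighbourhood of the caterpillar line. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{sec:proof}, and Theorem~\ref{sharp} in Section~\ref{sec:wall}. Appendix~\ref{app} contains a dimension count for singular spectral curves.

\section{Voros symbols and isomonodromy}\label{sec:formal}

In Section~\ref{ssec:stokes} we recall the facts about Stokes matrices that we need. Section~\ref{ssec:voros} defines the Voros symbols, and Section~\ref{ssec:cons} proves their conservation law.

\subsection{Canonical solutions}\label{ssec:stokes}

We use the following standard facts; see \cite{BJL}, \cite{Boalch} and \cite[\S2.1]{ANXZ}. Let $[A]$ be the diagonal part of $A$, and put $\theta^\pm(z)=\I uz+\frac{\I}{2\pi}[A]\log(\pm z)$. There are unique fundamental solutions $G_\pm$ of \eqref{ode} with
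\[
G_\pm(z)=(1+O(1/z))\,e^{\theta^\pm(z)/\eps}\qquad\text{as $z\to\infty$ in closed subsectors of }|\arg(\pm z)|<\pi .
\]
In the notation of \cite{ANXZ}, $G_+=F_+$ and $G_-=F_-e^{-[A]/2\eps}$. In the lower half-plane,
\[
G_+=G_-S_+ .
\]
The matrix $S_+$ is upper triangular with diagonal $e^{[A]/2\eps}$. The matrix $S$ is the clockwise monodromy of $G_+$, so its eigenvalues are $e^{\lambda_j^{(n)}(A)/\eps}$. Triangularity gives $S^{(k)}=(S_+^{(k)})^\dagger S_+^{(k)}$. Since $\varphi$ is skew-Hermitian for real $z$, the matrix $G_\pm(z)$ is unitary for $\pm z>0$.

Let $u(s)$ be a smooth path in $\Uid$. Put $r_{jl}=(\dot u_j-\dot u_l)/(u_j-u_l)$ for $j\neq l$, $r_{jj}=0$, and $B_{jl}=\frac{\I}{2\pi}r_{jl}A_{jl}$. The \emph{isomonodromy equation} is
\begin{equation}\label{iso}
\eps\dot A=[B,A].
\end{equation}
Along each of its solutions, $S_+(u(s),A(s),\eps)$ is constant (\cite{JMU}; see also \cite[\S1.1]{Xu}). Since $B$ is skew-Hermitian, the flow preserves $\Herm(n)$ and the spectrum, so it exists for all $s$. It also preserves Lebesgue measure, because its divergence is a multiple of $\sum_{j,l}r_{jl}(A_{ll}-A_{jj})=0$.

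\subsection{Voros symbols}\label{ssec:voros}

Let $\mu(z)$ be a simple eigenvalue of $\varphi(z)$ on a simply connected domain, let $\Pi$ be its eigenprojector, and let $\Theta'=\mu$. A \emph{WKB solution} on the sheet $\mu$ is a formal solution
\[
\psi=e^{\Theta/\eps}a,\qquad a=\sum_{m\ge0}\eps^ma_m(z),\qquad\text{that is,}\quad(\varphi-\mu)a_m=a_{m-1}',\quad a_{-1}=0 .
\]
This recursion determines $(1-\Pi)a_m$ from $a_{m-1}$. Its solvability condition $\Pi a_m'=0$ is a linear first order ODE for $\Pi a_m$. So, for fixed $\Theta$, the WKB solutions form a free $\C[[\eps]]$-module of rank one. They can be continued along any path on $\Gamma$ that avoids the ramification points of $z$, and they depend analytically on parameters.

In the coordinate $1/z$ the recursion is regular at infinity. Hence on the ray $\infty_j^\pm$ there is a unique WKB solution $\psi_j^\pm$ with
\[
\Theta=\theta^\pm_{jj}+O(1/z),\qquad a_0=e_j+O(1/z),\qquad a_m=O(1/z)\quad(m\ge1),
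\]
and its coefficients $a_m$ are holomorphic at infinity.

\begin{defi}
Let $(u,A)$ be regular, and let $\gamma$ be a path on $\Gamma$ from $\infty_j^{\sigma}$ to $\infty_l^{\sigma'}$ avoiding the ramification points. The \emph{Voros symbol} $X_\gamma$ is the factor for which $\psi^\sigma_j$, continued along $\gamma$, equals $X_\gamma\psi^{\sigma'}_l$.
\end{defi}

Thus $X_\gamma=\exp(\eps^{-1}Z(\gamma)+x_0+\eps x_1+\cdots)$, where
\[
Z(\gamma)=\lim\Big(\theta^\sigma_{jj}(z_0)+\int_{z_0}^{z_1}\omega-\theta^{\sigma'}_{ll}(z_1)\Big)
\]
as the endpoints $z_0,z_1$ go to infinity along the rays. The functions $\theta^\pm_{jj}$ are imaginary on the rays, and $\iota$ fixes the rays pointwise. Therefore $\iota\gamma-\gamma$ is a closed cycle with period $-2\re Z(\gamma)$.

Let $H(\Gamma)$ be the first integral homology of $\Gamma$ relative to the $2n$ rays. It contains $H_1(\Gamma;\mathbb Z)$. Since $\Gamma$ is connected, $H(\Gamma)$ is generated by paths between rays.

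\begin{lem}\label{sign}
Up to sign, $X_\gamma$ depends only on the class of $\gamma$, and it extends multiplicatively to $H(\Gamma)$.
\end{lem}

\begin{proof}
WKB solutions have abelian monodromy. So it suffices to show that the monodromy factor $\kappa$ around a ramification point of index $m$, lying over $z_0$, is $\pm1$.

Near $z_0$, the $m$ colliding eigenvalues are separated from the others. Solving Sylvester equations order by order gives a formal gauge transformation, holomorphic near $z_0$, that splits off the corresponding $m\times m$ block of the system \cite[\S25]{Wasow}. By uniqueness, the WKB solutions $\psi_1,\dots,\psi_m$ on the colliding sheets lie in this block. Their determinant is nonzero and solves a scalar equation with holomorphic coefficients, so it is single-valued. We may normalize them so that one turn around $z_0$ acts by $\psi_1\mapsto\psi_2\mapsto\dots\mapsto\psi_m\mapsto\kappa\psi_1$. Hence $(-1)^{m-1}\kappa=1$.
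\end{proof}

So, for a continuously varying class $\gamma$, the coefficients $Z(\gamma),x_1,x_2,\dots$ are real analytic functions on the regular locus. The same holds for $x_0$ modulo $\pi\I\mathbb Z$. In particular, $\re x_0$ and the derivatives of $x_0$ are well defined.

\subsection{A conservation law}\label{ssec:cons}

Let $\partial_s$ denote differentiation in the direction $\dot u$ at fixed $A$. Let $\vv$ be the vector field $A\mapsto[B,A]$. Both act at fixed $z$. The derivative along the flow \eqref{iso} is $\eps^{-1}D$, where $D=\eps\partial_s+\vv$. Put $\Omega=\I z\dot u+B$. From $[u,B]=\frac{\I}{2\pi}[\dot u,A]$ we get
\begin{equation}\label{flat}
\vv\varphi=[\Omega,\varphi],\qquad\partial_s\varphi=\partial_z\Omega .
\end{equation}
The first identity shows that $\vv P_{u,A}=0$. The two together say that $D-\Omega$ commutes with $\eps\partial_z-\varphi$.

\begin{pro}\label{cons}
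For every $\gamma\in H(\Gamma)$ we have $DX_\gamma=0$ as a formal series. Equivalently,
\[
\vv Z(\gamma)=0,\qquad\partial_sZ(\gamma)+\vv x_0=0,\qquad\partial_sx_m+\vv x_{m+1}=0\quad(m\ge0).
\]
\end{pro}

\begin{proof}
Let $\psi=\psi_j^\pm=e^{\Theta/\eps}a$. The function $\Theta$ depends only on $P_{u,A}$, so $\vv\Theta=0$. Therefore
\[
(D-\Omega)\psi=e^{\Theta/\eps}\big((\partial_s\Theta)a+Da-\Omega a\big).
\]
By \eqref{flat} this is a WKB solution on the same sheet. So it equals $c\psi$ for some $c\in\C[[\eps]]$ independent of $z$.

Look at the $j$-th component as $z\to\infty$. Order by order in $\eps$, we have $\partial_s\Theta=\I\dot u_jz+O(1/z)$ and $Da=O(1/z)$. Since $B_{jj}=0$, the $j$-th component of $\Omega a$ equals $\I\dot u_jz$ times that of $a$, up to $O(1/z)$. So the $j$-th component of $ca$ tends to zero, and $c=0$.

Thus $D-\Omega$ annihilates every $\psi^\pm_j$, and hence also their analytic continuations. Applying it to $X_\gamma\psi_l^{\sigma'}$ gives $DX_\gamma=0$ for paths. The general case follows by multiplicativity.
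\end{proof}

Along a solution of \eqref{iso} consisting of regular pairs, the sum telescopes:
\begin{equation}\label{telescope}
\frac{d}{ds}\log X_\gamma^{[N]}=\eps^N\,\partial_sx_N\qquad(N\ge0).
\end{equation}

\section{Whitham deformations of spectral curves}\label{sec:whitham}

In Section~\ref{ssec:periods} we show that real periods are local coordinates on the space of curves. In Section~\ref{ssec:adiabatic} we compare the isomonodromy flow with the deformation that keeps these coordinates fixed.

\subsection{Period coordinates}\label{ssec:periods}

Consider pairs $(u,P)$, where $u\in\Uid$ and $P(z,w)$ is a real polynomial with top degree part $\prod_j(w-2\pi u_jz)$. Let $\cM$ be the open set of pairs for which the curve $P=0$ is smooth and $P(0,w)$ has $n$ distinct real roots. A pair $(u,A)$ is regular exactly when $(u,P_{u,A})\in\cM$.

For $(u,P)\in\cM$, the curve $\Gamma=\{P=0,\ z\neq0\}$ is a smooth projective plane curve of genus $g=\frac12(n-1)(n-2)$ with $2n$ real points removed. The groups $H_1(\Gamma)$ and $H(\Gamma)$ form local systems on $\cM$. Let $H^\pm\subset H_1(\Gamma;\R)$ be the eigenspaces of $\iota$. Periods are real on $H^-$ and imaginary on $H^+$.

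\begin{lem}\label{coords}
For fixed $u$, the map $P\mapsto Z|_{H^-}$ is a local diffeomorphism.
\end{lem}

\begin{proof}
The involution $\iota$ reverses the intersection form of the compact curve, so both of its eigenspaces there have dimension $g$. The loops around the punctures lie in $H^-$ and span a space of dimension $2n-1$. Hence $\dim H^-=g+2n-1=\frac12n(n+1)$. This is also the dimension of the space of real polynomials $Q(z,w)$ of degree less than $n$. It remains to prove that the differential is injective.

The variation of $\omega$ in the direction $Q$ is
\[
-\frac{\I}{2\pi}\,\frac{Q\,dz}{z\,\partial_wP}.
\]
This form is holomorphic on $\Gamma$ and has at most simple poles at the punctures. Suppose that its periods on $H^-$ vanish. Then it has no residues, so it is holomorphic on the compact curve. All its periods are imaginary, so it is zero. Thus $Q$ vanishes on an irreducible curve of degree $n$, and $Q=0$.
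\end{proof}

\begin{defi}
A \emph{Whitham path} is a smooth path $(u(s),P_s)$ in $\cM$ along which $\re Z(\gamma)$ is constant for every closed cycle $\gamma$, transported continuously.
\end{defi}

Given $u(s)$, Lemma~\ref{coords} turns this condition into a smooth ODE for $P_s$ on $\cM$. So a Whitham lift of $u(s)$ is determined by its initial point and depends continuously on the data. It can be continued as long as it stays in a compact subset of $\cM$.

\subsection{Adiabatic invariance}\label{ssec:adiabatic}

\begin{pro}\label{adiabatic}
Let $(u(s),P_s)$, $0\le s\le1$, be a Whitham path with $P_0=P_{u(0),A}$. Let $A_\eps(s)$ be the solution of \eqref{iso} with $A_\eps(0)=A$. Then, as $\eps\to0$:
\begin{enumerate}
\item $P_{u(s),A_\eps(s)}=P_s+O(\eps)$, uniformly in $s$.
\item For each class $\gamma\in H(\Gamma)$, transported along the Whitham path, and each $N$,
\[
X^{[N]}_\gamma(u(1),A_\eps(1))=\pm X_\gamma^{[N]}(u(0),A)\,(1+O(\eps^N)).
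\]
\end{enumerate}
The estimates are uniform under small perturbations of $A$ and of the path $u(s)$.
\end{pro}

\begin{proof}
Choose a basis of $H^-$ consisting of integral cycles and transport it along the path. Let $I(s,P)$ be the vector of its periods. By Lemma~\ref{coords}, the map $(s,P)\mapsto(s,I(s,P))$ identifies a compact tube $\mathcal T$ around the Whitham path with $[0,1]\times\{|I-I(0,P_0)|\le r\}$, for some $r>0$. The homology local systems are trivial on $\mathcal T$.

The set of $(s,A')$ with $(s,P_{u(s),A'})\in\mathcal T$ is compact, because $P_{u,A'}(0,w)$ determines $\|A'\|$. On this set, the functions $\re x_0$ and $\partial_sx_N$ of any fixed class are bounded.

As long as the trajectory stays over $\mathcal T$, equation \eqref{telescope} with $N=0$ gives
\[
\frac{d}{ds}\big(\re Z(\gamma)+\eps\re x_0\big)=O(\eps).
\]
So $I$ changes by $O(\eps)$. For small $\eps$ the trajectory therefore never reaches the boundary $|I-I(0,P_0)|=r$, and (1) follows. Integrating \eqref{telescope} now gives (2). All constants are suprema over compact sets, which gives the uniformity.
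\end{proof}

By compactness, every $P_s$ in the proposition equals $P_{u(s),A'}$ for some Hermitian $A'$. Such an $A'$ has the same spectrum as $A$.

\section{WKB asymptotics near the caterpillar line}\label{sec:near}

In Section~\ref{ssec:paths} we construct the paths $\gamma^{(k)}_j$ for $u$ near the caterpillar line, and in Section~\ref{ssec:asy} we prove \eqref{mainasy} there. Adding a scalar $c$ to $u$ multiplies solutions by $e^{\I cz/\eps}$. This changes neither $S_+$ nor the Voros symbols, so from now on we take $u_1=0$.

\subsection{Distinguished paths}\label{ssec:paths}

Put
\[
\gap(A)=\min_{k,i,j}\big|\lambda^{(k)}_i(A)-\lambda^{(k+1)}_j(A)\big| .
\]
Say that $u$ is \emph{$\rho$-separated} if $u_k\le\rho^2(u_{k+1}-u_k)$ for $2\le k\le n-1$. For each $\rho>0$, this holds once $u$ is close enough to the caterpillar line. For such $u$ we can fix radii $R_1,\dots,R_n$ with
\begin{equation}\label{radii}
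2\pi R_ku_k\le\rho,\qquad2\pi R_k(u_{k+1}-u_k)\ge\rho^{-1},
\end{equation}
where the second condition is omitted for $k=n$.

Fix $a,\eta>0$, and suppose that $\|A\|\le a$ and $\gap(A)\ge\eta$. In this section $\rho$ is small in terms of $n,a,\eta$. Unless stated otherwise, implied constants depend only on $n,a,\eta$ and on the truncation order $N$.

Fix $k$ and write $R=R_k$. By interlacing, the eigenvalues of $A^{(k)}$ are at least $2\eta$ apart. Let $R/2\le|z|\le2R$, and let $w$ lie on one of the circles $|w-\lambda_j^{(k)}(A)|=\eta/2$. Split $M(z)-w$ into blocks according to $\C^n=\C^k\oplus\C^{n-k}$. The upper left block is $A^{(k)}-w+O(\rho)$, the off-diagonal blocks are bounded, and the lower right block has inverse $O(\rho)$. By the Schur complement formula,
\begin{equation}\label{resolvent}
(M(z)-w)^{-1}=\diag\big((A^{(k)}-w)^{-1},0\big)+O(\rho).
\end{equation}
Hence each circle encloses exactly one eigenvalue of $M(z)$, which is simple and holomorphic in $z$:
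\[
w_j(z)=\lambda^{(k)}_j(A)+O(\rho),\qquad1\le j\le k .
\]
Its eigenprojector is within $O(\rho)$ of that of $A^{(k)}$, extended by zero, and its reduced resolvent is $O(1)$. For $k=n$ all this holds on the whole disc $|z|\le2R$.

Let $V^{(k)}_j$ be the lift of the counterclockwise circle $|z|=R$ to the sheet $w_j$. These are the vanishing cycles of \cite[\S3.5]{ANXZ}. Since $w_j(\bar z)=\overline{w_j(z)}$, the number
\begin{equation}\label{xinear}
\xi^{(k)}_j=-Z(V^{(k)}_j)=\frac1{2\pi}\int_0^{2\pi}w_j(Re^{\I\vartheta})\,d\vartheta=\lambda^{(k)}_j(A)+O(\rho)
\end{equation}
is real.

Suppose now that $(u,A)$ is regular. Then $M(z)$ has simple spectrum for all real $z$, because a multiple eigenvalue of a Hermitian matrix would be a singular point of $P_{u,A}=0$. Let $C_k$ be the contour that runs from $+\infty$ to $R$ along the real axis, then to $-R$ along the lower semicircle, and then to $-\infty$ along the real axis. Let $\gamma^{(k)}_j$ be its lift starting on $\infty_j^+$, for $1\le j\le k$.

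By the min-max principle, the other $n-k$ eigenvalues of $M(\pm R)$ have sign $\pm$ and modulus at least $\rho^{-1}-a$. So $w_j(R)$ is the $j$-th smallest eigenvalue of $M(R)$, and $w_j(-R)$ is the $(k+1-j)$-th largest eigenvalue of $M(-R)$. It follows that $\gamma^{(k)}_j$ crosses the semicircle on the sheet $w_j$ and ends on $\infty^-_{k+1-j}$. Moreover $\iota\gamma^{(k)}_j-\gamma^{(k)}_j=V^{(k)}_j$.

\subsection{The asymptotics}\label{ssec:asy}

Let $E^{(k)}_i$ be the matrix unit on $\wedge^i\C^k$ that sends $e_{k-i+1}\wedge\dots\wedge e_k$ to $e_1\wedge\dots\wedge e_i$.

\begin{pro}\label{near}
For $a,\eta>0$ there is $\rho_0=\rho_0(a,\eta)>0$ with the following property. Let $\rho\le\rho_0$, let $u$ be $\rho$-separated, and let $\|A\|\le a$ and $\gap(A)\ge\eta$.
\begin{enumerate}
\item The error in \eqref{xinear} is at most $\eta/3$.
\item As $\eps\to0$, we have $\log\lambda^{(k)}_j(S)=\eps^{-1}\xi^{(k)}_j+O(1)$, uniformly in $u$ and $A$.
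\item If $(u,A)$ is regular, then for every $N\ge1$,
\begin{equation}\label{wedge}
\wedge^iS_+^{(k)}=\pm\Big(\prod_{j=k-i+1}^kX^{[N]}_{\gamma^{(k)}_j}\Big)\big(E^{(k)}_i+O(\eps^N)\big).
\end{equation}
For fixed $u$, this is uniform on compact sets of such $A$.
\end{enumerate}
\end{pro}

\begin{proof}
Part (1) holds for small $\rho_0$. Let $\widehat G_\pm$ be the first $k$ columns of $G_\pm$. By triangularity, $\widehat G_+=\widehat G_-S_+^{(k)}$ in the closed lower half-plane minus the origin.

\smallskip\noindent\emph{Step 1: a cone condition.}
Let $\psi=(\psi_{\rm I},\psi_{\rm II})\in\C^k\oplus\C^{n-k}$ be a solution in the span of the columns of $\widehat G_+$. We claim that
\begin{equation}\label{cone}
|\psi_{\rm II}(z_0)|\le|\psi_{\rm I}(z_0)|\qquad\text{for }|z_0|=R,\ \im z_0\le0 .
\end{equation}
We may assume $k<n$. Put $c=\frac12(u_k+u_{k+1})$, $z=z_0-\I y$ and $f(y)=e^{-cy/\eps}\psi(z)$ for $y\ge0$. Then
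\[
\eps\frac{df}{dy}=\Big(u-c+\frac{A}{2\pi z}\Big)f .
\]
Since $|z|\ge R$, condition \eqref{radii} gives, for small $\rho$,
\[
\eps\frac{d}{dy}\big(|f_{\rm II}|^2-|f_{\rm I}|^2\big)\ge\Big(u_{k+1}-u_k-\frac{a}{\pi R}\Big)|f|^2\ge0 .
\]
The asymptotics of $G_+$ show that $f(y)\to0$ as $y\to\infty$. This proves \eqref{cone}.

\smallskip\noindent\emph{Step 2: the semicircle.}
On $z=Re^{-\I\vartheta}$, $0\le\vartheta\le\pi$, the system reads $\eps\,d\psi/d\vartheta=\frac1{2\pi}M\psi$. Put $\sigma_j(\vartheta)=\frac1{2\pi}\int_0^\vartheta w_j\,d\vartheta$, so that $2\re\sigma_j(\pi)=\xi^{(k)}_j$. For $j\le k$ let
\[
\chi_j=e^{-\sigma_j/\eps}\sum_m\eps^mb_{j,m}(\vartheta)
\]
be a row vector WKB solution of the dual system $\eps\,d\chi/d\vartheta=-\frac1{2\pi}\chi M$. We normalize it so that $b_{j,0}(0)$ is a unit vector and, for $m\geq 1$, $b_{j,m}(0)$ is annihilated by the eigenprojector of $w_j$.

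The recursion for the $b_{j,m}$ involves only the eigenprojector and the reduced resolvent of $w_j$. By \eqref{resolvent} and the Cauchy estimates in $\log z$, all $b_{j,m}$ and their derivatives are $O(1)$. The eigenprojector has derivative $O(\rho)$, so $b_{j,0}(\vartheta)=b_{j,0}(0)+O(\rho)$.

Let $\bb(\vartheta)$ be the $k\times n$ matrix with rows $\sum_{m\le N}\eps^mb_{j,m}$, and put $W=\frac1{2\pi}\diag(w_1,\dots,w_k)$. Then
\[
\eps\frac{d\bb}{d\vartheta}+\frac1{2\pi}\bb M=W\bb+O(\eps^{N+1}),\qquad \bb=(U,0)+O(\rho+\eps),
\]
for a unitary $k\times k$ matrix $U$. By \eqref{cone}, for small $\rho$ and $\eps$,
\begin{equation}\label{compare}
\tfrac12|\psi|\le|\bb\psi|\le2|\psi|\qquad\text{for $\psi$ in the span of the columns of $\widehat G_+$}.
\end{equation}
So $Y=\bb\,\widehat G_+$ is invertible, $\|\widehat G_+Y^{-1}\|\le2$, and
\[
\eps\frac{dY}{d\vartheta}=\big(W+O(\eps^{N+1})\big)Y .
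\]
Put $T=Y(\pi)Y(0)^{-1}$, and let $\sigma=\sum_{j>k-i}\sigma_j$.

Among the sums of $i$ distinct eigenvalues $w_j$, the sum over $j>k-i$ has the largest real part, by at least $\eta$, at every $\vartheta$. Therefore the forward propagator of the unperturbed diagonal system on $\wedge^i\C^k$, normalized by the factor $e^{-\sigma/\eps}$, has norm at most one. From $0$ to $\pi$ it equals, up to an exponentially small error, the projector $E'$ onto $e_{k-i+1}\wedge\dots\wedge e_k$. By Duhamel's formula and Gronwall's inequality,
\begin{equation}\label{T}
\wedge^iT=e^{\sigma(\pi)/\eps}\big(E'+O(\eps^N)\big).
\end{equation}

With $Y_-=\bb(\pi)\widehat G_-(-R)$ we have
\begin{equation}\label{factor}
S_+^{(k)}=Y_-^{-1}\,T\,Y(0).
\end{equation}
The matrices $\widehat G_\pm(\pm R)$ are isometries. By \eqref{compare}, the singular values of $Y_-$ and $Y(0)$ lie in $[\frac12,2]$. Taking $N=1$, we obtain $\log\|\wedge^iS_+^{(k)}\|=\eps^{-1}\re\sigma(\pi)+O(1)$. Since $\|\wedge^iS_+^{(k)}\|^2=\prod_{j>k-i}\lambda^{(k)}_j(S)$, part (2) follows.

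\smallskip\noindent\emph{Step 3: the half-lines.}
Now let $(u,A)$ be regular. In this step the constants may depend on $u$ and on a compact set containing $A$. Continue $\psi^\pm_l$ along the real axis to $\pm R$, and let $\tilde\psi$ be its truncation at order $N$. Then
\[
\eps\tilde\psi'-\varphi\tilde\psi=\eps^{N+1}e^{\Theta/\eps}a_N',
\]
where $\Theta$ is imaginary and $a_N'=O(z^{-2})$. The matrix $G_\pm$ is unitary on the half-line, and $G_\pm^{-1}\tilde\psi\to e_l$ at infinity. Integrating the derivative of $G_\pm^{-1}\tilde\psi$ gives
\begin{equation}\label{real}
G_\pm(\pm R)\,e_l=\tilde\psi(\pm R)+O(\eps^N).
\end{equation}

The pairing of a dual WKB solution with a WKB solution is formally constant. On different sheets it vanishes, since its amplitude $h$ satisfies $\eps h'=(\mu-\tilde\mu)h$ with $\mu\neq\tilde\mu$. Put
\[
c_j^+=\chi_j\psi_j^+\big|_{z=R},\qquad c_j^-=e^{\sigma_j(\pi)/\eps}\chi_j\psi^-_{k+1-j}\big|_{z=-R}.
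\]
Each of these is an invertible power series in $\eps$ times an exponential of modulus one. By the definition of the Voros symbol,
\[
X_{\gamma^{(k)}_j}=e^{\sigma_j(\pi)/\eps}\,c_j^+/c_j^- .
\]
Let $J_k$ be the order reversing permutation matrix. With the $c_j^\pm$ truncated at order $N$, equation \eqref{real} gives
\[
Y(0)=\diag(c_j^+)+O(\eps^N),\qquad Y_-=\diag(c_j^-)\,J_k+O(\eps^N).
\]
Substituting these and \eqref{T} into the $i$-th exterior power of \eqref{factor} proves \eqref{wedge}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In Section~\ref{ssec:good} we define $\cG$ and prove the asymptotic statements. In Section~\ref{ssec:measure} we show that $\cG_u$ has full measure. Section~\ref{ssec:cor} proves Corollary~\ref{cor}.

\subsection{Transport of the expansion}\label{ssec:good}

\begin{defi}
A regular pair $(u,A)$ belongs to $\cG$ if there are $a,\eta>0$ and a Whitham path from $(u,P_{u,A})$ to some $(u',P')$ such that:
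\begin{itemize}
\item $u'$ is $\rho_0(a,\eta)$-separated;
\item every Hermitian $A'$ with $P_{u',A'}=P'$ has $\|A'\|<a$ and $\gap(A')>\eta$.
\end{itemize}
\end{defi}

The map $A'\mapsto P_{u',A'}$ is proper, so the second condition is open in $P'$. If we perturb $(u,A)$, we can perturb the path $u(s)$ while keeping its endpoint $u'$. Hence $\cG$ is open.

\begin{proof}[Proof of Theorem~\ref{main}(2),(3)]
Fix radii $R_k$ for $u'$. The paths $\gamma^{(k)}_j$ of Section~\ref{ssec:paths} are lifts of fixed contours, so they depend only on the curve. They are defined for $P'$ and for nearby spectral curves. Transport them back along the Whitham path to $\Gamma(u,A)$.

By Proposition~\ref{adiabatic}(1), for small $\eps$ the matrix $A_\eps(1)$ lies in a fixed compact set to which Proposition~\ref{near}(3) applies. So \eqref{wedge} holds at $(u',A_\eps(1))$. Its left side equals its value at $(u,A)$, by isomonodromy. By Proposition~\ref{adiabatic}(2), the product of Voros symbols on its right side differs from its value at $(u,A)$ by a factor $\pm(1+O(\eps^N))$. Therefore \eqref{wedge} holds at $(u,A)$, locally uniformly. By continuity, the sign is locally constant in $(u,A)$ and independent of small $\eps$.

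The entry of \eqref{wedge} in the position of $E^{(k)}_i$ gives the first formula in \eqref{mainasy}. Taking norms in \eqref{wedge}, and dividing the results for consecutive values of $i$, gives the second.

The periods $\xi^{(k)}_j$ are real, so they are constant along the Whitham path. At its endpoint they are within $\eta/3$ of a Gelfand--Tsetlin pattern with gap greater than $\eta$. So they interlace strictly.
\end{proof}

Note that $\xi^{(k)}_j=\lim_{\eps\to0}\eps\log\lambda^{(k)}_j(S)$. Thus $\xi(u,A)$ does not depend on the choice of Whitham path.

\subsection{Almost every curve reaches the caterpillar region}\label{ssec:measure}

Fix $u$, with $u_1=0$, and a ball $\bB=\{\|A\|<a\}$. We use the path
\[
u_j(\tau)=\tau^{2-j}u_j,\qquad0<\tau\le1,
\]
which starts at $u$ when $\tau=1$ and tends to the caterpillar line as $\tau\to0$. Let $A_\eps(\tau)$ solve \eqref{iso} along this path, with $A_\eps(1)=A$. For each $\eps$ and $\tau$, the map $A\mapsto A_\eps(\tau)$ is a volume preserving bijection of $\bB$.

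\begin{lem}\label{survive}
Let $0<\tau_1<1$. For almost every $A\in\bB$, the Whitham lift of $u(\tau)$ starting at $P_{u,A}$ exists on $[\tau_1,1]$.
\end{lem}

\begin{proof}
Multiply the discriminant of the homogenization of $P_{u(\tau),A}$ by the discriminant of $P_{u(\tau),A}(0,w)$, and clear the powers of $\tau$. This gives a real polynomial $\mathfrak D(\tau,A)$ which, for $0<\tau\le1$, vanishes exactly when $(u(\tau),A)$ is not regular. It depends on $A$ only through $P_{u(\tau),A}$, so $\vv\mathfrak D=0$. Hence
\begin{equation}\label{dD}
\frac{d}{d\tau}\mathfrak D(\tau,A_\eps(\tau))=(\partial_\tau\mathfrak D)(\tau,A_\eps(\tau)).
\end{equation}

We first claim that
\begin{equation}\label{finite}
\int_{\bB}\int_{\tau_1}^1\Big|\frac{\partial_\tau\mathfrak D}{\mathfrak D}\Big|\,d\tau\,dA<\infty .
\end{equation}
Put $m(A)=\min_{\tau\in[\tau_1,1]}|\mathfrak D(\tau,A)|$. This is a continuous semialgebraic function. By Lemma~\ref{codim}, the zero set of $\mathfrak D$ in $[\tau_1,1]\times\Herm(n)$ has dimension at most $n^2-1$. So its projection to $\Herm(n)$ is a null set, and $m>0$ almost everywhere.

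Where $m(A)>0$, the inner integral in \eqref{finite} is the total variation of $\log|\mathfrak D(\cdot,A)|$. The number of intervals of monotonicity is bounded in terms of the degree of $\mathfrak D$. So this variation is at most $C(1+|\log m(A)|)$. Being semialgebraic, $m$ satisfies a nontrivial polynomial identity $\sum_jc_j(A)m(A)^j=0$. On $\{m>0\}$ we may divide by a power of $m$ and assume $c_0\not\equiv0$. Then $|c_0|\le C'm$ almost everywhere on $\bB$. The logarithm of the modulus of a nonzero polynomial is locally integrable, so \eqref{finite} follows.

Now put
\[
v_\eps(A)=\int_{\tau_1}^1\Big|\frac{\partial_\tau\mathfrak D}{\mathfrak D}\Big|(\tau,A_\eps(\tau))\,d\tau .
\]
Since the flow preserves volume, $\int_\bB v_\eps$ equals the integral \eqref{finite} for every $\eps$. Apply Fatou's lemma along $\eps=1/p$, $p\to\infty$. For almost every $A$, we get that $\mathfrak D(1,A)\ne0$ and that $v_\eps(A)$ is bounded along some subsequence. By \eqref{dD}, there is then $c>0$ with $|\mathfrak D(\tau,A_\eps(\tau))|\ge c$ on $[\tau_1,1]$ along this subsequence.

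So the points $(u(\tau),P_{u(\tau),A_\eps(\tau)})$ of these trajectories lie in one compact subset of $\cM$. By Proposition~\ref{adiabatic}(1), the Whitham lift lies in the same compact set for as long as it exists in $[\tau_1,1]$. It therefore exists on the whole interval.
\end{proof}

\begin{lem}\label{pattern}
As $\tau\to0$, the supremum of $|\lambda^{(k)}_j(A')-\lambda^{(k)}_j(A'')|$, over all $j,k$ and all $A',A''\in\bB$ with $P_{u(\tau),A'}=P_{u(\tau),A''}$, tends to zero.
\end{lem}

\begin{proof}
Expand $P_{u(\tau),A}$ in principal minors of $w-A$. For $1\le k\le n$, the coefficient of $z^{n-k}$ is
\[
(-2\pi)^{n-k}\,u_{k+1}(\tau)\cdots u_n(\tau)\,\big(\det(w-A^{(k)})+O(\tau)\big),
\]
uniformly on $\bB$. So the characteristic polynomials of the corners of $A'$ and $A''$ differ by $O(\tau)$. The roots of monic polynomials are uniformly continuous functions of bounded coefficients.
\end{proof}

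\begin{proof}[Proof of Theorem~\ref{main}(1)]
Fix $\eta>0$. Choose $\tau_1$ so small that $u'=u(\tau_1)$ is $\rho_0(a,\eta)$-separated and the supremum in Lemma~\ref{pattern} is less than $\eta/2$. Let $\bB_\eta$ be the set of $A\in\bB$ whose Whitham lift reaches an endpoint $(u',P')$ such that every $A'$ with $P_{u',A'}=P'$ has $\gap(A')>\eta$. All these $A'$ have the spectrum of $A$, so they lie in $\bB$. Hence $\bB_\eta$ is an open subset of $\cG_u$.

Suppose that the lift of $A$ reaches $\tau_1$ but $A\notin\bB_\eta$. By the choice of $\tau_1$, every $A'$ with $P_{u',A'}=P'$ then has $\gap(A')<2\eta$. By Proposition~\ref{adiabatic}(1), all limit points of $A_\eps(\tau_1)$ as $\eps\to0$ are such matrices $A'$. So $\gap(A_\eps(\tau_1))<2\eta$ for all small $\eps$. Lemma~\ref{survive}, Fatou's lemma and preservation of volume now give
\begin{equation}\label{volume}
\vol(\bB\setminus\bB_\eta)\le\vol\{A\in\bB:\gap(A)<2\eta\}.
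\end{equation}
The set $\{\gap=0\}$ lies in the zero set of a nonzero product of resultants. So the right side of \eqref{volume} tends to zero with $\eta$. Since $a$ is arbitrary, $\cG_u$ has full measure.
\end{proof}

\subsection{The range of the exponents and other coordinates}\label{ssec:cor}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Keep the notation of the last proof. For $A\in\bB_\eta$, Propositions~\ref{adiabatic}(1) and~\ref{near}(1) give
\[
\limsup_{\eps\to0}\big|\xi^{(k)}_j(u,A)-\lambda^{(k)}_j(A_\eps(\tau_1))\big|\le\eta/3 .
\]
For any bounded uniformly continuous function $h$, preservation of volume gives
\[
\int_\bB h\big(\lambda(A_\eps(\tau_1))\big)\,dA=\int_\bB h\big(\lambda(A)\big)\,dA .
\]
Let $\eps\to0$ and then $\eta\to0$. By \eqref{volume}, $\int_\bB h(\xi(u,A))\,dA=\int_\bB h(\lambda(A))\,dA$. Density follows because $\lambda$ is a submersion from $\{\gap>0\}$ onto the interior of the cone \cite{GS}.

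(2) The minor $\Delta^{(k)}_i$ is an affine function of $(S_+)_{ik}$ with leading coefficient $\Delta^{(k-1)}_{i-1}$, where $\Delta_0^{(k-1)}=1$. Its other entries lie in earlier columns, or higher in column $k$. By induction, every entry is a rational function of the generalized minors. So $f$ is a ratio of two nonzero polynomials in them.

By \eqref{mainasy}, each monomial is asymptotic to a Voros symbol, up to sign. The real parts of the leading exponents of distinct monomials are distinct linear forms in $\xi$. By (1) and the submersion property, two such forms agree only on a null set, which is closed in $\cG_u$. Away from finitely many such sets, one monomial exponentially dominates the numerator and one dominates the denominator.
\end{proof}

\section{A wall on which the exponent does not exist}\label{sec:wall}

In this section we prove Theorem~\ref{sharp}. It was observed in \cite{ANXZ} that for $n=3$ the entry $(S_+)_{23}$ has two competing terms. We show that on a wall they cancel to exponential accuracy for a sequence of values of $\eps$. A symmetry then turns this entry into $\Delta^{(2)}_1$.

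Write $\lambda_j=\lambda^{(3)}_j(A)$, $\xi_j=\xi^{(2)}_j$ and $s_{jl}=(S_+)_{jl}$.

\subsection{The parameters}

Take $u=(0,1,u_3)$ with $u_3>2$ so large that $u$ is $\rho_0(2,\frac14)$-separated, and let
\[
A_0=\begin{pmatrix}0&1&0\\1&0&1\\0&1&0\end{pmatrix}.
\]
Then $\|A_0\|=\sqrt2$, $\gap(A_0)=\sqrt2-1>\frac14$, and $t_2=\lambda_2=0$. Near $A_0$, the equation $t_2=\lambda_2$ defines a smooth real hypersurface, because the eigenvector of $\lambda_2$ is not proportional to $e_2$.

The pair $(u,A_0)$ is regular. Indeed, $P_{u,A_0}=\ell_1\ell_2\ell_3-\ell_1-\ell_3$, where $\ell_j=w-2\pi u_jz$. There is no singular point with real $z$, since Jacobi matrices have simple spectrum. A non-real singular point and its conjugate would force the cubic to contain the line through them. Such a line has the form $\ell_j=c$. Restricting $P_{u,A_0}$ to it gives $c=0$ and $u_1+u_3=2u_j$, which is false.

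Let $\mathcal W$ be a neighbourhood of $A_0$ in the hypersurface on which $(u,A)$ is regular, $\|A\|<2$, $\gap(A)>\frac14$, and
\[
\kappa:=(u_3-u_2)|A_{12}|^2-(u_2-u_1)|A_{23}|^2>0 .
\]
Fix $A\in\mathcal W$. Proposition~\ref{near} applies, with $\xi^{(3)}_j=\lambda_j$ and $\xi^{(1)}_1=t_1$. From $\det S^{(2)}=e^{(t_1+t_2)/\eps}$ we get $\xi_1+\xi_2=t_1+t_2$. Strict interlacing then gives $\lambda_1<t_j<\lambda_3$ for all $j$.

\subsection{The cancellation}

Since $\Delta^{(3)}_2=s_{12}s_{23}-s_{13}s_{22}$, we have
\begin{equation}\label{s23}
s_{23}=\frac{s_{13}s_{22}}{s_{12}}\,(1+r),\qquad r=\frac{\Delta^{(3)}_2}{s_{13}s_{22}}\sim\pm e^{-t_2/2\eps}X_{\gamma^{(3)}_2}.
\end{equation}
The modulus of the prefactor is comparable to $e^{\beta/2\eps}$, where $\beta=\lambda_2+\lambda_3-\xi_2$, and $r$ is bounded. So $s_{23}=O(e^{\beta/2\eps})$.

\begin{lem}\label{modulus}
There is $c>0$ such that $|r|=1+O(e^{-c/\eps})$.
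\end{lem}

\begin{proof}
The singular values of $S_+$ are exactly $e^{\lambda_j/2\eps}$. Therefore
\[
\sum_{j,l}|s_{jl}|^2=\sum_je^{\lambda_j/\eps},\qquad\sum_{2\times2\text{ minors}}|\text{minor}|^2=\sum_{j<l}e^{(\lambda_j+\lambda_l)/\eps}.
\]
In the first sum, the terms other than $|s_{13}|^2$ are $O(e^{x/\eps})$ with $x\in\{t_1,t_2,t_3,\xi_2,\beta\}$. Each such $x$ is less than $\lambda_3$.

In the second sum, the nonzero minors other than $\Delta^{(3)}_2$ are $s_{jj}s_{ll}$ for $j<l$, $s_{11}s_{23}$, and $s_{12}s_{33}$. Their squared moduli are $O(e^{x/\eps})$, where $x$ is respectively
\[
t_j+t_l,\qquad t_1+\beta,\qquad \xi_2+t_3=\lambda_1+\lambda_2+\lambda_3-\xi_1 .
\]
Each of these is less than $\lambda_2+\lambda_3$.

So $|s_{13}|=e^{\lambda_3/2\eps}$ and $|\Delta^{(3)}_2|=e^{(\lambda_2+\lambda_3)/2\eps}$, up to factors $1+O(e^{-c/\eps})$. Finally, $s_{22}=e^{t_2/2\eps}=e^{\lambda_2/2\eps}$.
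\end{proof}

\begin{lem}\label{phase}
We have $\im Z(\gamma^{(3)}_2)\ne0$.
\end{lem}

\begin{proof}
Along $\gamma^{(3)}_2$ put $f=w-2\pi u_2z-t_2$. This function is holomorphic on the disc $|z|\le2R_3$, vanishes at $z=0$, and is $O(1/z)$ at infinity. Straightening the contour gives
\[
Z(\gamma^{(3)}_2)=\frac{t_2}2-\frac{\I}{2\pi}\int_{-\infty}^\infty f(z)\,\frac{dz}z .
\]
For real $z$, $f(z)$ is the middle eigenvalue of $K(z)=M(z)-2\pi u_2z-t_2$. Since $K_{22}=0$ and $\det(A-t_2)=0$, expansion of the determinant gives $\det K(z)=-2\pi\kappa z$. The extreme eigenvalues of $K(0)$ have opposite signs, and no eigenvalue vanishes for $z\ne0$. So the extreme eigenvalues have opposite signs for all real $z$, and $f(z)/z>0$ for $z\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
By \eqref{s23} and Lemma~\ref{phase}, a continuous branch of $\arg r(\eps)$ is unbounded as $\eps\to0$. So $r>0$ along one sequence $\eps\to0$, and $r<0$ along another. Along the first, $\eps\log|s_{23}|\to\beta/2$. Along the second, Lemma~\ref{modulus} gives $\limsup\eps\log|s_{23}|\le\beta/2-c$.

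We also have $\beta-t_2=\lambda_3-\xi_2>0$ and $\beta-t_3=\xi_1-\lambda_1>0$. So $\eps$ times the logarithm of the norm of the lower right $2\times2$ block of $S_+$ has no limit either.

It remains to apply a symmetry. The substitution $z\mapsto-z$ turns \eqref{ode} into the system for $(-u,A)$, whose canonical solutions are $G_\mp(-z)$. Its transition matrix is $G_+^{-1}G_-$, computed in the upper half-plane. By unitarity on the real axis, $G_\pm(\bar z)^\dagger=G_\pm(z)^{-1}$, so this matrix is $S_+^\dagger$. Reversing the order of the coordinates by $J=J_3$, we get
\[
S_+(-JuJ,\,JAJ,\,\eps)=J\,S_+(u,A,\eps)^\dagger J .
\]
The $(1,2)$ entry of this matrix is $\overline{s_{23}}$. Its upper left $2\times2$ block has the same norm as the lower right block of $S_+(u,A,\eps)$. The symmetry preserves regularity and the hypersurface $t_2=\lambda_2$. So the theorem holds for $-JuJ$ and the set $J\mathcal WJ$.
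\end{proof}

\appendix

\section{Singular spectral curves have codimension two}\label{app}

All dimensions in this appendix are real dimensions of semialgebraic sets.

\begin{lem}\label{codim}
For each $u\in\Uid$, the set of $A\in\Herm(n)$ for which $(u,A)$ is not regular has dimension at most $n^2-2$.
\end{lem}

\begin{proof}
If $(u,A)$ is not regular, then either $M(z)$ has a multiple eigenvalue for some real $z$, or the curve has a singular point with $z\notin\R$. Hermitian matrices with a multiple eigenvalue form a set of dimension $n^2-3$. Letting $z$ vary in $\R$, the first case gives dimension at most $n^2-2$.

In the second case let $(z,w)$ be the singular point. Put $K=M(z)-w$ and $c=\im w/(2\pi\im z)$. Then $K-K^\dagger=4\pi\I\,(\im z)(u-c)$. So every vector in $\ker K$ or $\ker K^\dagger$ is isotropic for the Hermitian form $h=u-c$. We find orthonormal vectors $v,v'$ that span a totally $h$-isotropic plane $W$, as follows.
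\begin{itemize}
\item If $\dim\ker K\ge2$, take $v,v'\in\ker K$.
\item If $\dim\ker K=1$, take unit vectors $v\in\ker K$ and $v'\in\ker K^\dagger$. The adjugate of $K$ is a nonzero multiple of $vv'^\dagger$. So the equations $\partial_wP=\partial_zP=0$ say that $v'^\dagger v=v'^\dagger uv=0$.
\end{itemize}
In both cases $Av=(w-2\pi zu)v$, and $Av'$ is given by the same formula with either $(z,w)$ or $(\bar z,\bar w)$. Thus the restriction $A|_W$ is determined, up to two possibilities, by the pair $(c,W)$, the three real numbers $\re z,\im z,\re w$, and the line $\C v\subset W$, which gives two more parameters. The matrix $A$ is then determined by its compression to $W^\perp$, which has $(n-2)^2$ parameters.

It remains to show that the pairs $(c,W)$ form a set of dimension at most $4(n-2)-3$. For $n=2$ there are none, since $u$ is not scalar. Let $n\ge3$. The Grassmannian of planes has dimension $4(n-2)$.

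Suppose first that $W\cap\ker h=0$. If the columns of $X$ are a basis of $W$, then $hX$ has rank two. So $X\mapsto X^\dagger hX\in\Herm(2)$ is a submersion at $X$. For each $c$, the isotropic planes of this kind therefore have codimension four. Letting $c$ vary gives the required bound.

Otherwise $c=u_j$ for some $j$. Then $W$ is the sum of $\C e_j$ and an isotropic line for a nondegenerate form on $\C^{n-1}$. Such lines form a set of dimension at most $2(n-2)-1\le4(n-2)-3$.

The total dimension is at most $4(n-2)-3+3+2+(n-2)^2=n^2-2$.
\end{proof}

\end{document}
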